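\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\src}[1]{[\![#1]\!]}
\newcommand{\re}{\operatorname{Re}}

\title[Type II blow-up with arbitrary solitons]{Construction of type II blow-up solutions with arbitrary solitons for the energy-critical wave equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove the converse of the soliton resolution theorem of Duyckaerts--Jia--Kenig--Merle for finite-time blow-up of
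$$\partial_t^2u-\Delta u=u^5,\qquad x\in\R^3.$$
Every nonempty finite list of traveling waves occurs at a single type II singularity. The steady states may change sign and may be degenerate, the velocities may coincide, and the bubbles follow prescribed timelike curves. Moreover, any incoming list can be joined to any outgoing list by a weak solution with one singular point. The key ingredient is an oscillating radiation of finite energy, whose quadratic self-interaction controls the whole kernel of the linearized operator.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study real solutions of the focusing quintic wave equation in three space dimensions,
\begin{equation}\label{eq:NLW}
\Box u:=\partial_t^2u-\Delta u=u^5. \tag{NLW}
\end{equation}
Write $\vec u=(u,\partial_tu)$ and $\mathcal H=\dot H^1(\R^3)\times L^2(\R^3)$. A solution on an interval $I$ is a distributional solution with $\vec u\in C(I;\mathcal H)$ and $u\in L^5_{\rm loc}(I;L^{10})$. Small data give global solutions, and a solution in a light cone is determined by its data on the base, see \cite{KM08}. The momentum and the energy
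$$E(\vec u)=\int_{\R^3}\Big(\frac12(\partial_tu)^2+\frac12|\nabla u|^2-\frac16u^6\Big)dx$$
are conserved.

Let $\Sigma$ be the set of nonzero $Q\in\dot H^1(\R^3)$ with $-\Delta Q=Q^5$. Besides the ground state $W=(1+|x|^2/3)^{-1/2}$, it contains sign-changing elements of arbitrarily large energy \cite{Di86,dPMPP11}, and it has not been classified. For $Q\in\Sigma$ and $|\ell|<1$, the Lorentz transform
$$Q_\ell(t,x)=Q\Big(x+\Big(\frac1{\sqrt{1-|\ell|^2}}-1\Big)\frac{\ell\cdot x}{|\ell|^2}\ell-\frac{t\ell}{\sqrt{1-|\ell|^2}}\Big)$$
is a traveling wave, equal to $Q$ when $\ell=0$. Its data at scale $\mu$ and position $a$ are denoted by
$$\vec Q_\ell[\mu,a](x)=\Big(\mu^{-\frac12}Q_\ell\Big(0,\frac{x-a}\mu\Big),\ \mu^{-\frac32}\partial_tQ_\ell\Big(0,\frac{x-a}\mu\Big)\Big).$$

A finite-time blow-up is of type II if $\vec u$ stays bounded in $\mathcal H$. Duyckaerts, Jia, Kenig and Merle \cite{DJKM17} proved that near each singular point, and along a sequence of times, such a solution is the sum of a fixed element of $\mathcal H$, a nonempty finite list of decoupled traveling waves, and an error tending to zero in $\mathcal H$. Their theorem places no restriction on the list. The aim of this paper is to determine \emph{which lists occur}.

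A single ground state occurs by the work of Krieger, Schlag and Tataru \cite{KST09}; see also \cite{KS14}, and \cite{HR12,Jen17} in dimensions $4$ and $5$. The construction of a singularity with several solitons was stated as an open problem in \cite{DJKM17}. Kadar \cite{Kad26} recently obtained any number of ground states, of arbitrary signs, moving on straight lines with distinct velocities. In dimension $4$, Collot and Li \cite{CL26} constructed a collision of two ground states.

Less is known for excited states. Yuan \cite{Yu20,Yu21} constructed global multi-solitons in dimensions $5$ and $4$ from excited states that are nondegenerate in the sense of \cite{DKM16}, meaning that the kernel of the linearized operator is generated by symmetries. This has been verified only for particular states, such as those of \cite{MW15}. Chen, Holmer and Shen \cite{CHS26a,CHS26b} constructed radiating solutions of \eqref{eq:NLW} whose profile keeps moving in a conformal class, and used a particular sign-changing state to produce a concentric two-bubble singularity. For wave maps, Colbrook \cite{Col26} realized a harmonic sphere as a bubble when the $L^2$ kernel of its Jacobi operator consists of translations.

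Our main result requires no hypothesis on the steady states or on the velocities.

\begin{definition}
A \emph{configuration} consists of $Q_1,\dots,Q_N\in\Sigma$, $N\ge1$, and curves $X_1,\dots,X_N\in C^\infty([0,1];\R^3)$ such that $X_j(0)=0$, the velocities $\ell_j=X_j'(0)$ satisfy $|\ell_j|<1$, and $X_j-X_k$ does not vanish to infinite order at $0$ for $j\ne k$.
\end{definition}

\begin{theorem}[main theorem]\label{thm:main}
For every configuration there is $\nu_0>1$, depending only on the curves, with the following property. For every $\nu\ge\nu_0$ and $\varepsilon>0$ there exist $t_0>0$, $\vec v\in\mathcal H$ with $\|\vec v\|_{\mathcal H}<\varepsilon$, and a solution $u$ of \eqref{eq:NLW} on $(0,t_0]$ such that
\begin{equation}\label{eq:main}
\lim_{t\to0}\Big\|\vec u(t)-\vec v-\sum_{j=1}^N\vec Q_{j,\ell_j}\big[|t|^\nu,X_j(t)\big]\Big\|_{\mathcal H}=0 .
\end{equation}
In particular, $u$ has a type II blow-up at $t=0$, and $x=0$ is its only singular point.
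\end{theorem}

The choice $X_j(t)=\ell_jt+jt^2e_1$ answers the question above.

\begin{corollary}[converse of the soliton resolution]
Every nonempty finite list of traveling waves, with repetitions allowed, is the list of bubbles at one singular point of a type II blow-up solution of \eqref{eq:NLW}.
\end{corollary}

The construction can be carried out on both sides of the singular time at once.

\begin{theorem}[continuation through the singularity]\label{thm:two}
Take one configuration for $t\ge0$ and another one, with curves defined on $[-1,0]$, for $t\le0$. For all large $\nu$ there is a distributional solution $u$ of \eqref{eq:NLW} on $[-t_0,t_0]\times\R^3$, with $\vec u$ weakly continuous in $\mathcal H$, which is a solution for $t\ne0$ and satisfies \eqref{eq:main} on each side, for the respective configuration and the same $\vec v$. If
$$\sum_j\frac{E(Q_j,0)}{\sqrt{1-|\ell_j|^2}}\,(1,\ell_j)$$
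is the same for the two configurations, then the energy and momentum of $u$ are independent of $t\neq0$.
\end{theorem}

\begin{remark}[on the regularity and the parameters]
The solutions have finite energy and are bounded near the bubbles for $t\ne0$, but we do not claim that they are smooth. The radiation which reaches a bubble at time $t$ oscillates at frequency $t^{-\nu}$ or higher. We prescribe the list of waves and their trajectories; we do not classify the possible scales. For ground states with distinct velocities, \cite{Kad26} gives more regularity and all exponents $\nu>1$.
\end{remark}

As in \cite{KST09}, we fix the scale in advance, construct an approximate solution and correct it by a contraction. The steps are the following.
\begin{itemize}
\item[Step 1.] A wave $\psi$ oscillating on top of $Q$ exerts the mean force $10Q^3\overline{\psi^2}$, where the bar denotes the time average. For a narrow beam, its pairing with a zero mode $J$ is close to a line integral of $Q^3J$. We show that finitely many beams can be balanced, and that varying their intensities acts on every zero mode. This needs $|Q|\approx|x|^{-1}$ at infinity, which we arrange by a conformal deformation that disappears as $t\to0$.
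\item[Step 2.] With the intensities as extra unknowns, the linearized equation is solvable at every real frequency. Hence it has a right inverse on bounded functions of time. This inverse is not causal, so unstable eigenvalues play no role.
\item[Step 3.] We transfer these model solutions to thin tubes around the curves. An explicit free wave cancels the long-range field of the bubbles on all the curves, even when they are tangent.
\item[Step 4.] We solve the perturbed equation in a weighted $L^\infty$ space near the origin, and extend the solution by the small data theory.
\end{itemize}

The use of a free wave to meet the solvability condition of the scaling mode follows \cite{KST09,Kad26}. Motion along a conformal class appears in \cite{CHS26a,CHS26b}. Writing a prescribed mean as a positive combination of squares of oscillations is an idea of Nash \cite{Na54}, see also \cite{DS13}.

The paper is organized as follows. Section \ref{sec:spec} treats the model problem around one steady state, and Section \ref{sec:trans} relates it to the wave equation near a curve. The approximate solution is constructed in Section \ref{sec:appro}. Sections \ref{sec:lin} and \ref{sec:nonlin} deal with the linear and nonlinear terms of the perturbed equation. Both theorems are proved in Section \ref{sec:proof}.

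We use the following notation.
\begin{itemize}
\item $\jy=(1+|y|^2)^{1/2}$. The cutoff $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\item $G_\pm g(t,x)=\int\frac{g(t\mp|x-x'|,x')}{4\pi|x-x'|}dx'$ are the retarded and advanced potentials. In the model variables $(s,y)$ they are written $G^0_\pm$.
\item Functions are Borel, and supremum bounds hold at every point.
\item $Y$ is the Banach space of functions on $\R^3$ with norm $\|g\|_Y=\sup\jy^{7/2}|g|$.
\end{itemize}

\section{Spectral analysis of the linearized operator}\label{sec:spec}

\subsection{The kernel}
For $Q\in\Sigma$ let
$$V=5Q^4,\qquad\mathcal K(Q)=\{J\colon\R^3\to\R\mid \Delta J+VJ=0,\ |J|\lesssim\jy^{-1}\}.$$
Let $f^*(y)=|y|^{-1}f(y/|y|^2)$ be the Kelvin transform. By stereographic projection, $Q$ corresponds to an $H^1$ solution of the Yamabe equation on $S^3$, which is smooth \cite{Tr68} and hence analytic. Elements of $\mathcal K(Q)$ correspond to bounded solutions of the linearized equation, for which the pole is a removable singularity. So $\mathcal K(Q)$ has finite dimension, and $Q^*$ and $J^*$ are analytic on $\R^3$. Also $\int VJ=4\pi J^*(0)$.

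\begin{lemma}[conformal deformation]\label{lem:conf}
For $Q\in\Sigma$ there are $Q_p\in\Sigma$, $0\le p\le1$, with $Q_0=Q$, with $Q_p^*(0)\ne0$ for $p>0$, and with
\begin{equation}\label{eq:Qp}
|\partial_p^k\partial_y^\gamma Q_p|\lesssim_{k,\gamma}\jy^{-1-|\gamma|}.
\end{equation}
The spaces $\mathcal K(Q_p)$ have bases which are smooth in $p$ and obey the same bounds.
\end{lemma}

\begin{proof}
Take a short vector $e\ne0$ at which the first nonzero Taylor term of $Q^*$ does not vanish. Then $Q^*(pe)\neq0$ for $0<p\le1$. The map $f\mapsto(f^*(\cdot+pe))^*$ is the action of a smooth one-parameter group of conformal diffeomorphisms of $S^3$. Apply it to $Q$ and to a basis of $\mathcal K(Q)$.
\end{proof}

In the rest of this section $0<p\le1$, and we write $Q,V,\mathcal K$ for $Q_p$, $5Q_p^4$, $\mathcal K(Q_p)$. All bounds are locally uniform in $p\in(0,1]$. Put $\mathcal K'=\{J\in\mathcal K\mid\int VJ=0\}$.

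\begin{lemma}[line integrals]\label{lem:xray}
Let $J\in\mathcal K\setminus\{0\}$. There is a line $l$ with $\int_lQ^3J\ne0$. If $J\in\mathcal K'$, there is a line with $\int_lQ^3J<0$.
\end{lemma}

\begin{proof}
The first nonzero Taylor term of $J^*$ is a homogeneous harmonic polynomial $H$ of some degree $m$, and $m\geq1$ if $J\in\mathcal K'$. With $c=Q^*(0)\ne0$ we have
$$Q^3J=c^3|y|^{-4-m}H(y/|y|)+O(|y|^{-5-m}).$$
For orthonormal $\omega,\omega'$, the integral over the line $r\omega+\R\omega'$ is therefore $c^3r^{-3-m}(I(\omega,\omega')+O(r^{-1}))$, where
$$I(\omega,\omega')=\int_{-\pi/2}^{\pi/2}\cos^{m+2}\phi\ H(\omega\cos\phi+\omega'\sin\phi)\,d\phi .$$
On a great circle, $H$ is a combination of $e^{ik\phi}$ with $|k|\le m$ and $k\equiv m \pmod 2$. For such $k$,
$$\int_{-\pi/2}^{\pi/2}\cos^{m+2}\phi\ e^{ik\phi}d\phi=\frac{\pi}{2^{m+2}}\binom{m+2}{(m+2+k)/2}>0.$$
Rotating $(\omega,\omega')$ in its plane, we see that $I\equiv0$ would force $H=0$ on every great circle. Thus $I\not\equiv0$. If $m\ge1$, the average of $I$ over all orthonormal pairs is zero, so $I$ takes both signs. It remains to take $r$ large.
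\end{proof}

\subsection{The resolvent}
For $\eta\in\R$ let $R(\eta)$ be convolution with $e^{-i\eta|y|}/(4\pi|y|)$, so that $G^0_\pm(e^{i\eta s}g)=e^{i\eta s}R(\pm\eta)g$. Set
$$\mathcal T(\eta)=1-VR(\eta).$$
We use two classical facts \cite{Ag75,Ka59}. First,
\begin{equation}\label{eq:agmon}
\|\jy^{-1}R(\eta)\jy^{-1}\|_{L^2\to L^2}\lesssim|\eta|^{-1},\qquad|\eta|\ge1.
\end{equation}
Second, if $V$ is real, $|V|\lesssim\jy^{-4}$ and $\eta\neq0$, then $g=VR(\eta)g$ has no nonzero solution with $\jy g\in L^2$.

\begin{lemma}\label{lem:T}
The operators $\mathcal T(\eta)$ are Fredholm of index zero on $Y$. They are smooth in $p$ with values in $C_b^{5/4}(\R_\eta;\mathcal L(Y))$. For $\eta\ne0$ they are invertible, uniformly for $|\eta|\ge\frac14$. The range of $\mathcal T(0)$ is $\{f\mid\int fJ=0\text{ for all }J\in\mathcal K\}$, and on this range $\mathcal T(0)$ has a right inverse given by an operator on $Y$ which is smooth in $p$.
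\end{lemma}

\begin{proof}
We have $|R(\eta)g|\lesssim\jy^{-1}\|g\|_Y$, and $\nabla R(\eta)g$ is bounded for fixed $\eta$. So $VR(\eta)$ is compact by the Arzel\`a--Ascoli theorem. The kernel of $\partial_\eta R$ is $-ie^{-i\eta|y-y'|}/4\pi$, and $\int|y-y'|^{1/4}\langle y'\rangle^{-7/2}dy'\lesssim\jy^{1/4}$. Thus $R(\eta)$ is of class $C_b^{5/4}$ as a map $Y\to\jy^{1/4}L^\infty$, and $V$ maps the latter space into $Y$.

For $\eta\ne0$, injectivity is the second fact above. If $\mathcal T(\eta)g=f$ and $|\eta|$ is large, then \eqref{eq:agmon} gives $\|\jy g\|_2\lesssim\|f\|_Y$. By Cauchy--Schwarz, $\|R(\eta)g\|_\infty\lesssim\|\jy g\|_2$. Hence $\|g\|_Y\lesssim\|f\|_Y$.

The kernel of $\mathcal T(0)$ is spanned by $V\mathcal K$. Its range annihilates $\mathcal K$, because $J=R(0)VJ$ for $J\in\mathcal K$. Since the index is zero, this identifies the range. For a smooth basis $(J_l)$ of $\mathcal K$, the matrix $\int VJ_lJ_{l'}$ is positive definite. Therefore $g\mapsto\mathcal T(0)g+\sum_l(\int gJ_l)VJ_l$ is invertible, and its inverse is the required operator.
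\end{proof}

\subsection{Balanced radiation}

\begin{definition}
Real functions $(\psi,q)$ of $(s,y)\in\R\times\R^3$ form a \emph{scattering pair} if
\begin{equation}\label{eq:pair}
\psi=G_+^0(V\psi+q)-G^0_-q .
\end{equation}
For a triple $\mathbf g=(g,\psi,q)$ we set
$$\|\mathbf g\|_*=\sup_{s,y}\Big(\jy^{\frac72}\big(|g|+|\partial_sg|+|q|+|\partial_{s,y}q|\big)+\jy\big(|\psi|+|\partial_{s,y}\psi|\big)\Big).$$
\end{definition}

In a scattering pair, $\psi$ solves $(\partial_s^2-\Delta-V)\psi=0$ and $q$ prescribes its incoming part. Given a Schwartz function $\sigma$ and $\eta\neq0$, define
\begin{equation}\label{eq:P}
P^0(\eta)=(R(\eta)-R(-\eta))\sigma,\qquad P(\eta)=P^0(\eta)+R(\eta)\mathcal T(\eta)^{-1}VP^0(\eta).
\end{equation}
Then $P=P^0+R(\eta)VP$, so $(\re(e^{i\eta s}P(\eta)),\re(e^{i\eta s}\sigma))$ is a scattering pair. Also $|P|+|\nabla P|\lesssim_{\eta,\sigma}\jy^{-1}$.

\begin{lemma}[beams]\label{lem:beam}
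For every line $l$ there are Schwartz functions $\sigma_n$ such that the corresponding functions $P(n)$ satisfy $\int F|P(n)|^2dy\to\int_lF$ as $n\to\infty$, for every continuous $F=O(\jy^{-4})$.
\end{lemma}

\begin{proof}
Take orthonormal affine coordinates $(y_\perp,y_3)$ in which $l=\{y_\perp=0\}$. Since
$$P^0(n)=-\frac{in}{8\pi^2}\int_{S^2}e^{in\omega\cdot y}\,\widehat\sigma(n\omega)\,d\omega,$$
any smooth density on the sphere can be obtained. So we can choose $\sigma_n$ with
$$P^0(n)=\frac1{2\pi}\int_{\R^2}e^{i(y_\perp\cdot\xi+y_3\sqrt{n^2-|\xi|^2})}\,n^{-\frac12}\varphi(n^{-\frac12}\xi)\,d\xi,$$
where $\varphi\in C_c^\infty(\{|\xi|<1\})$ and $\|\varphi\|_2=1$. By Plancherel's theorem, for each $y_3$,
$$\|P^0(n)\|_{L^2(dy_\perp)}=1,\qquad\||y_\perp|P^0(n)\|_{L^2(dy_\perp)}\lesssim n^{-\frac12}(1+|y_3|).$$
Dominated convergence in $y_3$ proves the claim for $P^0(n)$. Moreover $\|\jy^{-1}P^0(n)\|_2\lesssim1$, so \eqref{eq:agmon} and $P=P^0+RVP$ give $\|\jy^{-1}(P(n)-P^0(n))\|_2\lesssim n^{-1}$.
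\end{proof}

\begin{proposition}[balanced radiation]\label{prop:base}
There are distinct positive integers $n_i$, Schwartz functions $\sigma_i$, and smooth real functions $a_i(p)$ and $\kappa(p)$ on $(0,1]$, with the supports of the $a_i$ locally finite, such that the following holds. Let $P_i(\eta)$ be given by \eqref{eq:P} with $\sigma=\sigma_i$, let $P_i=P_i(n_i)$, and put
$$\psi_0=\sum_ia_i\re(e^{in_is}P_i),\qquad q_0=\sum_ia_i\re(e^{in_is}\sigma_i).$$
\par (a) The functionals $J\mapsto a_i\int Q^3|P_i|^2J$ span the dual of $\mathcal K$.
\par (b) There is a real trigonometric polynomial $g_0$ in $s$, with coefficients in $Y$ that are smooth in $p$, such that
\begin{equation}\label{eq:g0}
g_0=V(G^0_+g_0+\kappa)+10Q^3\psi_0^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $p_0$. By Lemma \ref{lem:xray} and compactness of the unit spheres of $\mathcal K$ and $\mathcal K'$, finitely many lines suffice for both conclusions of that lemma. These conclusions persist under small perturbations of the functionals. By Lemma \ref{lem:beam}, they hold for finitely many functionals $L_i(J)=\int Q^3|P_i|^2J$, whose frequencies $n_i$ may be taken distinct and as large as we wish.

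Thus the $L_i$ span the dual of $\mathcal K$, and the subspace $\{(L_i(J))_i\mid J\in\mathcal K'\}$ meets the closed positive orthant only at $0$. Separating it from the unit simplex, we find $\beta_i>0$ with $\sum\beta_iL_i=0$ on $\mathcal K'$. So for some $\kappa\in\R$,
\begin{equation}\label{eq:balance}
\int\Big(5Q^3\sum_i\beta_i|P_i|^2+\kappa V\Big)J=0\qquad\text{for all }J\in\mathcal K .
\end{equation}
As a linear system for $\beta$, this has full rank and is smooth in $p$. It therefore has a smooth positive solution $\beta(p)$ in a neighborhood $O$ of $p_0$, on which the $L_i$ still span.

Choose a locally finite family of smooth bump functions $\chi_O$, supported in such neighborhoods and without a common zero in $(0,1]$. This can be done with all frequencies distinct: cover the intervals $[2^{-k-1},2^{-k}]$ one after another, each by finitely many neighborhoods, and then select the frequencies. Indeed, the choice of lines is stable under small changes of $p$, and the convergence in Lemma \ref{lem:beam} is locally uniform in $p$, so $O$ can be fixed before the frequencies. On such an $O$, \eqref{eq:balance} has a positive solution $(\beta,\kappa)$ at each point and a smooth one near each point, and convex combinations give a smooth solution $(\beta(p),\kappa_O(p))$ on all of $O$. Set $a_i=\chi_O\sqrt{\beta_i}$ and $\kappa=\sum\chi_O^2\kappa_O$. Then (a) holds.

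The mean in $s$ of $10Q^3\psi_0^2+\kappa V$ is $5Q^3\sum a_i^2|P_i|^2+\kappa V$. It lies in the range of $\mathcal T(0)$ by \eqref{eq:balance}. We obtain (b) by applying Lemma \ref{lem:T} to each Fourier coefficient.
\end{proof}

\subsection{The model equation}

\begin{proposition}\label{prop:model}
There are linear maps $F\mapsto\mathbf g=(g,\psi,q)$, defined on real $F\in C_b^3(\R;Y)$ and depending on $p\in(0,1]$, such that $(\psi,q)$ is a scattering pair,
\begin{equation}\label{eq:model}
g-VG^0_+g-20Q^3\psi_0\psi=F,
\end{equation}
and $\|\mathbf g\|_*+\|\partial_p\mathbf g\|_*\lesssim\|F\|_{C_b^3(\R;Y)}$, locally uniformly in $p$.
\end{proposition}

\begin{proof}
We use Fourier multipliers in $s$. Let $m(\eta)$ be an operator-valued function of class $C_b^{5/4}$. The derivative of $m(\eta)/(1+\eta^2)$ has $L^1$ modulus of continuity $O(h^{1/4})$. So the inverse Fourier transform $k$ of $m(\eta)/(1+\eta^2)$ is $O(\langle s\rangle^{-5/4})$, and $m(D)F:=k*(1-\partial_s^2)F$ maps $C_b^3$ to $C_b^1$. Identities between symbols give the corresponding identities between operators, with $R(\pm D)=G^0_\pm$. For $F$ compactly supported in $s$ this follows by Fourier transform, and in general by truncation and dominated convergence.

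For bounded real functions $c_i(s)$ with spectrum in $[-\frac14,\frac14]$, put
$$\psi=\sum_i\re\big(e^{in_is}P_i(n_i+D)c_i\big),\qquad q=\sum_ic_i\re(e^{in_is}\sigma_i).$$
Here the symbol $P_i(n_i+\eta)$ is cut off to $|\eta|<\frac12$, and it is $C^{5/4}$ with values in $\jy^{1/4}L^\infty$. Thus $V\psi,q\in C_b^\infty(\R;Y)$, and \eqref{eq:pair} holds. The integral formula \eqref{eq:pair} then gives $|\psi|+|\partial_{s,y}\psi|\lesssim\jy^{-1}\sum\|c_i\|_\infty$. Since the $n_i$ are distinct positive integers,
$$20Q^3\psi_0\psi=\sum_iB_i(D)c_i+F',$$
where $F'\in C_b^\infty(\R;Y)$ has spectrum in $\{|\eta|\ge\frac34\}$, and
$$B_i(\eta)=5a_iQ^3\Big(\overline{P_i}\,P_i(n_i+\eta)+P_i\,\overline{P_i(n_i-\eta)}\Big)\in Y.$$

We have $B_i(0)=10a_iQ^3|P_i|^2$. By Lemma \ref{lem:T} and Proposition \ref{prop:base}(a), the operator
$$\mathcal A(p,\eta)\colon(g,c)\mapsto\mathcal T(\eta)g-\sum_iB_i(\eta)c_i$$
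is onto at $\eta=0$. At a point $(p_0,0)$ it has a bounded right inverse $S^0$ involving finitely many $i$, and $S^0(\mathcal AS^0)^{-1}$ is a right inverse nearby. For $\eta\ne0$, $(\mathcal T(\eta)^{-1},0)$ is a right inverse. A partition of unity in $(p,\eta)$ gives a right inverse $S=(S_0,(S_i)_i)$ for all $(p,\eta)$, with $S_i=0$ for $|\eta|\ge\frac14$, such that $S$ and $\partial_pS$ are of class $C_b^{5/4}$ in $\eta$. Averaging $S(\eta)$ with $\overline{S(-\eta)}$, we may assume that $S(D)$ preserves real functions.

Take $c_i=S_i(D)F$. This determines $\psi$, $q$ and $F'$. Then take $g=S_0(D)(F+F')$. Since $S_i(D)F'=0$, we get $\mathcal T(D)g=F+\sum B_i(D)c_i+F'$, which is \eqref{eq:model}. The bounds follow from the multiplier estimate, applied to the symbols and to their $p$-derivatives.
\end{proof}

\section{The transference estimate}\label{sec:trans}

Fix a configuration. Only small times matter, so we may assume that the $X_j$ are defined on $\R$ with $\sup|X_j'|<1$. From now on, \emph{an exponent $C$ depends only on the curves, and not on $\nu$}. Implicit constants may depend on $\nu$ and on the $Q_j$. We take $\nu$ large compared with the finitely many exponents $C$ that occur. Put
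$$\rho=|t|+|x|,\qquad D_T=\{t>0,\ \rho<T\}.$$
Implicit constants are independent of the small number $T$.

\subsection{Coordinates and weights}
Let $\gamma_j(\tau)$ be the curve $(t,X_j(t))$ parametrized by proper time, with $\gamma_j(0)=0$. Let $E_1,E_2,E_3$ be an orthonormal frame normal to it, transported by $E_a'=\alpha_a\gamma_j'$, where $\gamma_j''=\sum\alpha_aE_a$. At $\tau=0$ we take the standard frame boosted with velocity $\ell_j$. The Fermi coordinates $(\tau,z)\mapsto\gamma_j(\tau)+\sum z_aE_a(\tau)$ are smooth coordinates near the origin. In them the volume element is $\mathsf n\,d\tau dz$, and
\begin{equation}\label{eq:fermi}
\Box=\mathsf n^{-1}\partial_\tau\mathsf n^{-1}\partial_\tau-\Delta_z-\mathsf n^{-1}\alpha\cdot\nabla_z,\qquad\mathsf n=1+\alpha(\tau)\cdot z .
\end{equation}
For $\tau>0$ we set, omitting the index $j$,
$$\lambda=\tau^\nu,\qquad y=z/\lambda,\qquad s=-\tau^{1-\nu}/(\nu-1),$$
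so that $ds=d\tau/\lambda$. Define the core and the tube
$$\Gamma_j^0=\{|y|\le\lambda^{-3/4}\},\qquad\Gamma_j=\{|y|\le2\lambda^{-3/4}\}.$$
Since $|X_j(t)-X_k(t)|\gtrsim t^C$, the tubes are disjoint near the origin.

In estimates that are not restricted to a neighborhood of one curve, $\lambda$ means $\rho^\nu$. This is consistent up to constants, because $\rho\approx\tau\approx t$ where $|z|\ll\tau$. Our weights are
$$d_j=|x-X_j(t)|+\lambda,\qquad\Theta_j=\lambda^{\frac12}d_j^{-1},\qquad M_j=\lambda d_j^{-\frac72},\qquad\Theta=\sum_j\Theta_j,\qquad M=\sum_jM_j.$$
In $\Gamma_j$ we have $\Theta\approx\lambda^{-1/2}\jy^{-1}$, $M\approx\lambda^{-5/2}\jy^{-7/2}$, and $d_k\gtrsim\tau^C$ for $k\ne j$. Outside the cores all $d_j\gtrsim\lambda^{1/4}$. Hence
\begin{equation}\label{eq:W5}
\Theta^5\lesssim M\quad\text{everywhere},\qquad\Theta^5\lesssim\lambda^{9/8}M\quad\text{outside the cores}.
\end{equation}
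Sources in the tubes are switched off smoothly at a small fixed time $\tau_0\gg T$. This has no effect in $\{\rho<T\}$ and is not displayed.

\begin{lemma}[potentials]\label{lem:pot}
Let $g$ be supported in $\{t\ge0\}$, and let $k\ge0$. In the statements about $G_-$, assume that $g$ is supported in $\Gamma_j$.
\par (a) If $|g|\le\rho^kM_j$, then $|G_\pm g|\lesssim\rho^k\Theta_j$ for $t\ge0$.
\par (b) If $|g|\le\rho^kM_j$ and $g$ vanishes within distance $r$ of a point $Z$, then $|G_\pm g|\lesssim\rho^k\lambda^{1/2}/r$ at $Z$.
\par (c) If $k>0$ and $|g|\le\rho^kd_j^{-2}$, then $|G_+g|\lesssim\rho^k|\log\rho|$.
\end{lemma}

\begin{proof}
Let $Z=(t,x)$, and let $(t',x')$ be a point of its light cone which contributes to the integral. For $G_+$ we have $\rho'\le\rho$. For $G_-$ we have $t'=t+|x-x'|$ and $|x'|\le v t'$ with a fixed $v<1$, so $\rho'\approx t+|x|$.

The map $x'\mapsto\tilde x'=x'-X_j(t\mp|x-x'|)$ is uniformly bi-Lipschitz and sends $x$ to $\tilde x=x-X_j(t)$. On the dyadic piece $\rho'\approx\rho_1$, with $\lambda_1=\rho_1^\nu$, we use
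\begin{gather*}
\int\frac{\lambda_1\,d\tilde x'}{(|\tilde x'|+\lambda_1)^{7/2}|\tilde x-\tilde x'|}\lesssim\frac{\lambda_1^{1/2}}{|\tilde x|+\lambda_1},\qquad
\int\frac{\lambda_1\,d\tilde x'}{(|\tilde x'|+\lambda_1)^{7/2}}\lesssim\lambda_1^{1/2},\\
\int_{|\tilde x'|\lesssim\rho_1}\frac{d\tilde x'}{(|\tilde x'|+\lambda_1)^{2}|\tilde x-\tilde x'|}\lesssim|\log\rho_1| .
\end{gather*}
Summing over $\rho_1\lesssim\rho$ gives (b) and (c). In (a), a piece with $\rho_1\ll\rho$ occurs only for $G_+$. In that case $|t-|x||\lesssim\rho_1$, so $|\tilde x|\gtrsim\rho\gtrsim d_j$. Thus (a) follows too.
\end{proof}

\subsection{From the model to the tubes}
Apply Section \ref{sec:spec} to each $Q_j$. Let $\Lambda(p)$ be a locally bounded function on $(0,1]$ which, for all $j$, dominates the constant in Proposition \ref{prop:model}, as well as $|\kappa|$, $\|(g_0,\psi_0,q_0)\|_*$ and the same quantities for the $p$-derivatives. Choose a smooth positive function $p(\tau)$, tending to $0$ as $\tau\to0$ so slowly that
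\begin{equation}\label{eq:slow}
\Lambda(p(\tau))\lesssim|\log\tau|,\qquad|(\tau\partial_\tau)^kp|\lesssim_k1 .
\end{equation}
Near the $j$-th curve, $Q,V,\psi_0,q_0,g_0,\kappa$ denote the objects attached to $Q_j$ at the parameter $p(\tau)$.

For a function $g(\tau;s,y)$ of independent variables, define a source in $\Gamma_j$ by
$$\src g_j=\lambda^{-\frac52}\chi(\lambda^{\frac34}|y|)\,g(\tau;s(\tau),y).$$
For a family of triples $\mathbf g(\tau)=(g,\psi,q)$, define
$$\mathcal W_j\mathbf g=G_+\src{g+V\psi+q}_j-G_-\src q_j,\qquad\text{so that}\quad\Box\,\mathcal W_j\mathbf g=\src{g+V\psi}_j .$$
The operators $G^0_\pm$ always act in $(s,y)$ with $\tau$ fixed.

\begin{proposition}[transference]\label{prop:trans}
Suppose that $\|\mathbf g\|_*+\|\tau\partial_\tau\mathbf g\|_*\le\tau^k$ with $k\geq0$, and that $(\psi,q)$ is a scattering pair for each $\tau$. Then $|\mathcal W_j\mathbf g|\lesssim\rho^k\Theta_j$ in $D_T$, and in $\Gamma_j\cap D_T$
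$$\lambda^{\frac12}\mathcal W_j\mathbf g=G^0_+g+\psi+O\big(\tau^k(\lambda/\tau)^{\frac7{10}}\jy^{\frac25}\big).$$
\end{proposition}

\begin{proof}
The first claim is Lemma \ref{lem:pot}(a). By \eqref{eq:pair}, it remains to compare $\lambda^{1/2}G_\pm\src f_j$ with $G^0_\pm f$ when
$$|f|+|\partial_sf|+|\tau\partial_\tau f|\lesssim\tau^k\jy^{-7/2}.$$
Fix a point $(\tau,y)$ of the tube, and let $b=\lambda/\tau$. Points of the tube on its light cone have $\tau'=\tau+O(\lambda^{1/4})$ and $|y'|\le3\lambda^{-3/4}$. For such $y'$, put $r=|y-y'|$ and $m=\jy+\langle y'\rangle$. Note that $bm\ll1$.

Use the inertial coordinates with origin $\gamma_j(\tau)$ and axes $\gamma_j'(\tau),E_a(\tau)$. The given point is $(0,\lambda y)$. The curve $y'=\mathrm{const}$, parametrized by $\tau'$, passes through $(0,\lambda y')$ at $\tau'=\tau$, and its velocity is $(1,0)+O(|\tau'-\tau|+b|y'|)$. It meets the past, respectively future, light cone of the given point exactly once. There
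$$\tau'=\tau\mp\lambda r(1+O(bm)),\qquad\lambda(\tau')=\lambda(1+O(bm)),\qquad s(\tau')=s\mp r+O(bm^2),$$
and the spatial distance to the given point is $\lambda r(1+O(bm))$.

Write the potential as an integral of $\delta(t-t'\mp|x-x'|)/(4\pi|x-x'|)$ against the volume element $\mathsf n\lambda(\tau')^3d\tau'dy'$, and integrate in $\tau'$. The Jacobian is $1+O(bm)$. We obtain
$$\lambda^{\frac12}G_\pm\src f_j=\int_{\R^3}\frac1{4\pi r}\Big(f(\tau;s\mp r,y')+O\big(\tau^k\langle y'\rangle^{-\frac72}\min\{1,bm^2\}\big)\Big)dy'.$$
The error term also accounts for the cutoff and for $|y'|>3\lambda^{-3/4}$, because $bm^2\ge1$ when $|y'|\gtrsim\lambda^{-3/4}$. Finally, $\min\{1,bm^2\}\le b^{7/10}m^{7/5}$ and $\int r^{-1}m^{7/5}\langle y'\rangle^{-7/2}dy'\lesssim\jy^{2/5}$.
\end{proof}

\section{Construction of the approximate solution}\label{sec:appro}

\subsection{A free wave with prescribed traces}

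\begin{lemma}\label{lem:trace}
Let $c_j(\tau)$ be real locally Lipschitz functions with $|c_j|+|c_j'|\lesssim\lambda^{1/2}\tau^{-C}$. For $\nu$ large, there is a solution $h$ of $\Box h=0$ in a full neighborhood of the origin such that
$$h(\gamma_j(\tau))=c_j(\tau)\quad(\tau>0),\qquad|h|+|\partial h|\lesssim\lambda^{1/2}\rho^{-C},\qquad h=0\quad\text{for }t\le-|x|.$$
Moreover, $\vec h$ is continuous in time with values in $H^1_{\rm loc}\times L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
For an orthonormal basis $\theta,\theta',\theta''$ of $\R^3$, set $\xi=t+\theta\cdot x$ and $\zeta=(\theta'+i\theta'')\cdot x$. Every function $F(\xi)\zeta^m$, with $m\ge0$ an integer, is a free wave. Each curve can be parametrized smoothly by $\xi\approx\tau$. Let $\zeta_j(\xi)$ be the value of $\zeta$ on $\gamma_j$.

For $j\ne k$, write $X_j-X_k=t^{m}d+O(t^{m+1})$ with $d\neq0$. The kernel of the linear map $(\xi,\zeta)$ is spanned by $(1,-\theta)$. So $\zeta_j-\zeta_k$ vanishes to order exactly $m$, unless $(0,d)$, $(1,\ell_k)$ and $(1,-\theta)$ are linearly dependent. This happens only when $\theta+\ell_k\in\R d$, which excludes two unit vectors $\theta$. Choosing $\theta$ outside a finite set, we get $|\zeta_j-\zeta_k|\gtrsim\xi^C$ for all $j\ne k$.

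Regard $c_j$ as a function of $\xi$. Put $h=0$ for $\xi\le0$, and
$$h=\re\sum_jc_j(\xi)\prod_{k\ne j}\frac{\zeta-\zeta_k(\xi)}{\zeta_j(\xi)-\zeta_k(\xi)}\qquad\text{for }\xi>0.$$
The coefficients of this polynomial in $\zeta$, and their derivatives, are $O(\xi^{\nu/2-C})$. They are therefore Lipschitz across $\xi=0$. Since $\xi\le\rho$, all the claims follow.
\end{proof}

\subsection{The bulk term}
Choose $\epsilon_0>0$ so small that $\{|z|\le2\epsilon_0\tau\}$ lies in a cone $\{|x|\le vt\}$ with $v<1$, and define
$$U_j=\chi\Big(\frac{|z|}{\epsilon_0\tau}\Big)\lambda^{-\frac12}Q(y),\qquad S_j=\chi\Big(\frac{|z|}{\epsilon_0\tau}\Big)\lambda^{-\frac52}Q(y)^5 .$$
Both are extended by zero. By \eqref{eq:Qp} and \eqref{eq:slow}, $|\partial_\tau^k\partial_z^\gamma U_j|\lesssim\lambda^{1/2}\tau^{-k}d_j^{-1-|\gamma|}$. Hence \eqref{eq:fermi} gives $\Box U_j=S_j+e_j'+e_j''$, where $e_j''=-\mathsf n^{-1}\alpha\cdot\nabla_zU_j$ and
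\begin{equation}\label{eq:e}
|e_j'|\lesssim\lambda^{\frac12}\rho^{-2}d_j^{-1},\qquad|\partial e_j'|\lesssim\lambda^{\frac12}\rho^{-2}d_j^{-2},\qquad|e_j''|\lesssim\lambda^{\frac12}d_j^{-2}.
\end{equation}
Let $e'=\sum e_j'$ and $e''=\sum e_j''$. Since $G_+$ commutes with derivatives and $d_j\lesssim\rho$, Lemma \ref{lem:pot}(c) yields
\begin{equation}\label{eq:Ge}
|G_+e'|+|\partial G_+e'|\lesssim\lambda^{\frac12}\rho^{-3},\qquad|G_+e''|\lesssim\lambda^{\frac12}|\log\rho| .
\end{equation}
In $\Gamma_j$, the function $\Psi_j=\sum_{k\ne j}U_k-G_+e'$ therefore satisfies $|\Psi_j|+|\partial\Psi_j|\lesssim\lambda^{1/2}\tau^{-C}$.

\subsection{The correction and its error}
The amplitude of the radiation is
$$A=\lambda^{\frac12}\tau^{-\frac14}.$$
With this choice, $A^2$ dominates the force of size $\lambda$ needed to follow the curve, while the energy flux $A^2/\lambda$ is integrable in time. Let $h$ be given by Lemma \ref{lem:trace} with
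$$c_j(\tau)=\lambda^{-\frac12}A^2\kappa-\Psi_j(\gamma_j(\tau)),$$
and define
\begin{equation}\label{eq:u0}
u_0=\sum_jU_j-G_+(e'+e'')+h+\sum_j\mathcal W_j(A^2g_0,A\psi_0,Aq_0).
\end{equation}

\begin{proposition}\label{prop:app}
In $D_T$ we have $|u_0|\lesssim\rho^{-C}\Theta$ and
\begin{equation}\label{eq:err}
|\Box u_0-u_0^5|\lesssim\lambda|\log\rho|\,M .
\end{equation}
In $\Gamma_j\cap D_T$ we have $|u_0|\lesssim\Theta$ and
\begin{equation}\label{eq:coef}
5\lambda^2u_0^4=V+20AQ^3\psi_0+O\big(\lambda\tau^{-C}\jy^{-\frac52}\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:slow}, Proposition \ref{prop:trans} applies to the last terms of \eqref{eq:u0} with $\tau^k=\lambda^{1/2}\tau^{-1/3}$. Thus $|u_0|\lesssim\Theta+\lambda^{1/2}\rho^{-C}$. This gives both bounds on $u_0$, since $\Theta\gtrsim\lambda^{1/2}/\rho$, and $\lambda\tau^{-C}\lesssim\jy^{-1}$ in the tubes.

In $\Gamma_j$, the choice of $h$ and the gradient bounds give
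$$\lambda^{\frac12}(\Psi_j+h)=A^2\kappa+O(\lambda^2\tau^{-C}|y|)=A^2\kappa+O(\lambda).$$
The terms $\mathcal W_k$ with $k\ne j$ contribute $O(\lambda^{3/2}\tau^{-C})$ to $\lambda^{1/2}u_0$. The transference error of $\mathcal W_j$ is $O(\lambda^{6/5}\tau^{-C}\jy^{2/5})$. Together with \eqref{eq:Ge}, this gives
\begin{equation}\label{eq:exp}
\lambda^{\frac12}u_0=Q+A\psi_0+A^2(G^0_+g_0+\kappa)+O\big(\lambda|\log\tau|\jy^{\frac12}\big).
\end{equation}
The left side and the three explicit terms are $O(\jy^{-1})$, and hence so is the remainder. Taking the fourth power gives \eqref{eq:coef}. Taking the fifth power and using \eqref{eq:g0}, we get
$$\lambda^{\frac52}u_0^5=Q^5+AV\psi_0+A^2g_0+O\Big(\lambda|\log\tau|\jy^{-\frac72}+\tau^{-C}\big(\lambda^{\frac32}\jy^{-4}+\lambda^2\jy^{-3}\big)\Big).$$
Since $\jy\lesssim\lambda^{-3/4}$, the first error term dominates the others. On the other hand,
$$\Box u_0=\sum_jS_j+\sum_j\src{AV\psi_0+A^2g_0}_j .$$
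In $\Gamma_j^0$ we have $|S_k|\lesssim\lambda^{9/8}M$ for $k\neq j$, so \eqref{eq:err} holds there.

By \eqref{eq:g0}, $|g_0|\lesssim\tau^{-1}\jy^{-4}$, so $|\Box u_0|\lesssim\Theta^5$ everywhere. Outside the cores, \eqref{eq:W5} shows that both $\Box u_0$ and $u_0^5$ are $O(\lambda^{9/8}\rho^{-C}M)$.
\end{proof}

\section{The perturbed equation}\label{sec:lin}

We seek $u=u_0+w$, and first construct an approximate right inverse of $\Box-5u_0^4$. Set
$$\mu=\lambda\rho^{-\frac18},\qquad\mu_1=\lambda\tau^{-\frac16},\qquad\delta=10^{-3}.$$
Let $\mathcal X_T$ be the Banach space of real functions on $D_T$, extended by zero, with norm $\|f\|=\sup|f|/(\mu M)$. Let $\mathcal V$ be equal to $\lambda^{-2}\chi(\lambda^{3/4}|y|)V$ in each tube and to zero elsewhere, and put $K=\mathcal VG_+$. By Lemma \ref{lem:pot}(a),
\begin{equation}\label{eq:K}
|Kf|\lesssim\mu\Theta^5\|f\|\lesssim\mu M\|f\|.
\end{equation}
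Proposition \ref{prop:model} needs sources with three time derivatives. The next lemma provides them.

\begin{lemma}[smoothing]\label{lem:smooth}
There are linear maps $f\mapsto F_j$ from $\mathcal X_T$ to $C_b^3(\R;Y)$, bounded uniformly in $T$, such that $|F_j|\lesssim\jy^{-4}\|f\|$ and
$$\Big|K^2f-\sum_j\src{\mu_1F_j}_j\Big|\lesssim\rho^\delta\mu M\|f\|\qquad\text{in }D_T.$$
\end{lemma}

\begin{proof}
Let $\|f\|\le1$. Write $\phi(s,y)=\lambda^{1/2}G_+\mathcal VG_+f$ in the coordinates of the $j$-th curve. Then $|\phi|\lesssim\mu$, and $K^2f=\src{V\phi}_j$ in $\Gamma_j$. Put $L=\tau^{-\delta}$. We claim that
\begin{equation}\label{eq:mod}
|\phi(s,y)-\phi(s',y)|\lesssim\mu L^{-1}\qquad\text{if }|y|\le2\lambda^{-\frac34},\quad|s-s'|\le L^{-12}.
\end{equation}

The corresponding points $Z_1,Z_2$ are at distance $O(\lambda L^{-12})$. Let $\mathcal V_0(Z)=\chi(|Z-Z_1|/(L\lambda))\mathcal V(Z)$, and let $f_0$ be the restriction of $f$ to $|Z-Z_1|\le3L\lambda$. By Lemma \ref{lem:pot}(b), replacing $\mathcal V$ by $\mathcal V_0$ changes $\phi$ at both points by $O(\mu L^{-1})$. By the same lemma, $|G_+(f-f_0)|\lesssim\mu\lambda^{-1/2}L^{-1}$ on the support of $\mathcal V_0$. Since $\lambda^{-1/2}|\mathcal V|\lesssim M$, replacing $f$ by $f_0$ also changes $\phi$ by $O(\mu L^{-1})$.

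Now rescale space-time by the fixed number $\lambda(\tau)$. Then $\mathcal V_0$ is bounded and Lipschitz, and $f_0$ is $O(\mu)$ and supported in a ball of radius $3L$. The operator $G_+\mathcal V_0G_+$ has a bounded kernel. It vanishes unless $Z-Z'=(d_0,d)$ satisfies $d_0\ge|d|$, and there it equals
$$k(Z,Z')=\frac1{32\pi^2}\int_{S^2}\mathcal V_0\Big(\frac{Z+Z'}2+\frac12\Big(d\cdot\omega,\ m\omega+\frac{(d\cdot\omega)d}{d_0+m}\Big)\Big)d\omega,\qquad m=\sqrt{d_0^2-|d|^2}.$$
For $d=0$ this follows from polar coordinates, and the general case follows by a Lorentz boost.

The argument of $\mathcal V_0$ is Lipschitz in $(Z,Z',m)$. On the relevant set, $m$ is $\frac12$-H\"older in $Z$ with constant $O(L^{1/2})$. The symmetric difference of the two past cones meets the support of $f_0$ in measure $O(L^3L^{-12})$. Hence
$$\int_{\operatorname{supp}f_0}|k(Z_1,Z')-k(Z_2,Z')|\,dZ'\lesssim L^{\frac92}L^{-6}+L^{-9}\lesssim L^{-1}.$$
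The factor $\lambda^{1/2}$ changes by a relative amount $O(\lambda/\tau)$ between the two points. This proves \eqref{eq:mod}.

Extend $\phi$ by zero outside $\{\tau<\tau_0,\ |y|\le3\lambda^{-3/4}\}$. Let $\vartheta\in C_c^\infty(-1,1)$ have integral one. With $\tau=\tau(s)$, put
$$F_j(s,y)=\mu_1^{-1}V(y)\int L^{12}\vartheta\big(L^{12}(s-s')\big)\phi(s',y)\,ds'.$$
This vanishes for $\tau\ge2\tau_0$, and we extend it by zero to all larger $s$. Three derivatives in $s$ cost at most $L^{36}$, and $\mu L^{36}\lesssim\mu_1$ because $\frac18+36\delta<\frac16$. The approximation bound follows from \eqref{eq:mod}.
\end{proof}

Let $(g,\psi,q)$ be the triple given by Proposition \ref{prop:model} for the source $F_j$ and the parameter $p(\tau)$. Define
\begin{equation}\label{eq:H}
\mathcal Pf=G_+(f+Kf)+\sum_j\mathcal W_j\Big(\mu_1g,\ \frac{\mu_1}A\psi,\ \frac{\mu_1}Aq\Big).
\end{equation}

\begin{proposition}[parametrix]\label{prop:lin}
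In $D_T$ we have $|\mathcal Pf|\lesssim\lambda^{1/2}\Theta\|f\|$ and
$$(\Box-5u_0^4)\mathcal Pf=f+\mathcal Ef,\qquad\|\mathcal Ef\|\lesssim T^\delta\|f\|.$$
\end{proposition}

\begin{proof}
Let $\|f\|\le1$ and $w=\mathcal Pf$. Since $\mu_1/A=\lambda^{1/2}\tau^{1/12}$, \eqref{eq:slow} shows that Proposition \ref{prop:trans} applies with $\tau^k=\lambda^{1/2}$. With \eqref{eq:K} this gives the bound on $w$. We also have
\begin{equation}\label{eq:boxw}
\Box w=f+Kf+\sum_j\src{\mu_1g+\tfrac{\mu_1}AV\psi}_j .
\end{equation}

In the core $\Gamma_j^0$, Proposition \ref{prop:trans} gives
$$\lambda^{\frac12}w=\lambda^{\frac12}G_+(f+Kf)+\mu_1G^0_+g+\frac{\mu_1}A\psi+O\big(\lambda^{\frac65}\tau^{-C}\jy^{\frac25}\big).$$
The error includes the contributions of the other tubes. The first two terms on the right are $O(\lambda\tau^{-C}\jy^{-1})$. Multiplying by \eqref{eq:coef}, and using $\lambda^{1/2}|w|\lesssim\lambda^{1/2}\jy^{-1}$, we find
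$$5u_0^4w=Kf+K^2f+\src{\mu_1VG^0_+g+\tfrac{\mu_1}AV\psi+20\mu_1Q^3\psi_0\psi}_j+O(\lambda^{\frac65}\tau^{-C}M).$$
Subtracting this from \eqref{eq:boxw} and using \eqref{eq:model}, we obtain
$$\mathcal Ef=\src{\mu_1F_j}_j-K^2f+O(\lambda^{\frac65}\tau^{-C}M).$$
This is $O(\rho^\delta\mu M)$ by Lemma \ref{lem:smooth}.

Outside the cores, we estimate each term separately. By \eqref{eq:W5}, the terms $5u_0^4w$, $Kf$ and $\src{\mu_1V\psi/A}_j$ are $O(\lambda^{13/8}\rho^{-C}M)$. By \eqref{eq:model} and $|F_j|\lesssim\jy^{-4}$, we have $|g|\lesssim\tau^{-1}\jy^{-4}$. So $\src{\mu_1g}_j=O(\lambda^{11/8}\rho^{-C}M)$ there. All these terms are $O(\rho^\delta\mu M)$.
\end{proof}

\section{The nonlinear terms}\label{sec:nonlin}

We treat both theorems together. Write $u^+[f]=u_0+\mathcal Pf$. The formulas \eqref{eq:u0} and \eqref{eq:H} define this function in the full neighborhood $\{\rho<T\}$. For $t<0$, only $h$ and the advanced potentials remain. They are free waves there, and they vanish for $t\le-|x|$. A point with $t\leq0$ is at distance $\gtrsim\rho$ from the tubes. So Lemmas \ref{lem:trace} and \ref{lem:pot}(b) give
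\begin{equation}\label{eq:past}
|u_0|\lesssim\lambda^{\frac12}\rho^{-C},\qquad|\mathcal Pf|\lesssim\lambda^{\frac12}\rho^{-C}\|f\|\qquad\text{for }t\le0.
\end{equation}
For Theorem \ref{thm:two}, let $u^-[f^-]$ be obtained from the second configuration by reflecting time, performing the same construction, and reflecting back. For Theorem \ref{thm:main}, put $u^-=0$ and omit $f^-$.

\begin{proposition}\label{prop:fix}
For $T$ small there are $f^\pm$ with $\|f^\pm\|\le1$ such that $u=u^+[f^+]+u^-[f^-]$ satisfies $\Box u=u^5$ in $\{\rho<T,\ t\ne0\}$.
\end{proposition}

\begin{proof}
In $D_T$ we have $\Box u^-=0$. By Proposition \ref{prop:lin}, the equation there reads
\begin{equation}\label{eq:fix}
f^+=(u_0^5-\Box u_0)-\mathcal Ef^++\mathcal N(\mathcal Pf^+)+\big((u^++u^-)^5-(u^+)^5\big),
\end{equation}
where $\mathcal N(w)=(u_0+w)^5-u_0^5-5u_0^4w$. There is a symmetric equation for $f^-$. We estimate the right side for $\|f^\pm\|\le1$.

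The first term has norm $O(T^{1/8}|\log T|)$ by \eqref{eq:err}. The second is linear, of norm $O(T^\delta)$. For the third, Propositions \ref{prop:app} and \ref{prop:lin} and \eqref{eq:W5} give
$$|\mathcal N(\mathcal Pf)-\mathcal N(\mathcal P\tilde f)|\lesssim(|u_0|+\Theta)^3\lambda\Theta^2\|f-\tilde f\|\lesssim\lambda M\|f-\tilde f\|=\rho^{\frac18}\mu M\|f-\tilde f\|.$$
The last term is supported in $\{|x|\ge t\}$, where all $d_j\approx\rho$. By \eqref{eq:past} for $u^-$, this term and its Lipschitz constant with respect to $(f^+,f^-)$ are $O(\lambda^{5/2}\rho^{-C})$, whereas $\mu M\gtrsim\lambda^2$.

So the system \eqref{eq:fix} defines a contraction of the product of the unit balls when $T$ is small.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $u$ be given by Proposition \ref{prop:fix}. Let $\tilde u$ be $u$ minus all the bulk terms $U_j$, from both sides of $t=0$.

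\begin{lemma}[energy of the remainder]\label{lem:energy}
The pair $\chi(4|x|/T)(\tilde u,\partial_t\tilde u)$ belongs to $C([-\frac T4,\frac T4];\mathcal H)$, with norm $O(T^{1/6})$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider the terms of $u^+$. Only sources in $\{\rho\lesssim T\}$ matter. Multiplication by the cutoff is bounded on $\mathcal H$ uniformly in $T$, by Hardy's inequality. The term $h$ is covered by Lemma \ref{lem:trace}.

By \eqref{eq:e} and the support of $U_j$, the functions $e'(t)$ and $e''(t)$ are bounded in $L^2$. The sources $f$, $Kf$, $\src{A^2g_0}_j$ and $\src{\mu_1g}_j$ are $O(\lambda\rho^{-2/3}M)$, so their $L^2$ norms at time $t$ are $O(t^{-2/3})$. All these sources have norm $O(T^{1/3})$ in $L^1_tL^2_x$, and the energy inequality applies.

The remaining sources come from the scattering pairs. They are supported in $\Gamma_j$, and the norm $\|\cdot\|_*$ controls their first derivatives in $(s,y)$. Cut such a source smoothly into pieces $H_k$ supported where $\tau\approx\tau_k=2^{-k}\lesssim T$. Then $|\partial H_k|\lesssim\lambda^{-1/2}\tau_k^{-1/3}M_j$. For $0\le t\lesssim\tau_k$, the function $G_\pm H_k$ is supported in $\{\rho\approx\tau_k\}$. There Lemma \ref{lem:pot}(a) gives
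$$|\partial G_\pm H_k|\lesssim\tau_k^{-\frac13}d_j^{-1},\qquad\text{hence}\qquad\|\partial G_\pm H_k(t)\|_{L^2}\lesssim\tau_k^{\frac16}.$$
At all other times, the same bound follows from conservation of the free energy. Each $G_\pm H_k$ is continuous with values in $\mathcal H$, since $H_k\in L^1_tL^2_x$. The series over $k$ converges uniformly, with sum $O(T^{1/6})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:two}]
Let $\vec v$ be the value at $t=0$ of the pair in Lemma \ref{lem:energy}. For $T$ small, $\|\vec v\|_{\mathcal H}<\varepsilon$, and $\vec v$ is the initial datum of a global solution $v$ of \eqref{eq:NLW}.

In the region $\{|t|<|x|<T/4-|t|\}$, the bulk terms vanish, and $u=\tilde u$ is a bounded solution of finite energy with the same data as $v$. This region is a union of light cones with bases in $\{t=0\}$, so $u=v$ there. Let $t_0=T/20$. For $|t|\le t_0$, keep $u$ on $\{|x|\le T/8\}$ and replace it by $v$ on $\{|x|\ge T/8\}$. For $t\neq0$, the resulting function is locally bounded on the first set. It is therefore a solution of \eqref{eq:NLW} on $\R^3$ for $0<|t|\le t_0$. By Lemma \ref{lem:energy},
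$$\vec u(t)-\sum_j\vec U_j(t)\to\vec v\quad\text{in }\mathcal H\qquad\text{as }t\to0^+,$$
and likewise as $t\to0^-$ in Theorem \ref{thm:two}.

It remains to identify $\vec U_j(t)$. Let $\tau_j(t)$ be the proper time of $\gamma_j$ at time $t$. Translate $\vec U_j(t)$ by $X_j(t)$ and rescale it by $\tau_j(t)^\nu$. The space-time gradient of the result is $O(\langle x\rangle^{-2})$, uniformly in $t$. The differential of the Fermi coordinates at the origin is the boost with velocity $\ell_j$. Also $p(\tau)\to0$ and $\lambda/\tau\to0$. So this gradient converges pointwise to $\partial_{t,x}Q_{j,\ell_j}(0,\cdot)$. By dominated convergence,
$$\big\|\vec U_j(t)-\vec Q_{j,\ell_j}[\tau_j(t)^\nu,X_j(t)]\big\|_{\mathcal H}\to0 .$$
Now $\tau_j(t)^\nu/t^\nu\to(1-|\ell_j|^2)^{\nu/2}$. Since $\Sigma$ is invariant under scaling and $\nu_0$ does not depend on the steady states, we remove this constant by starting the construction from a rescaled $Q_j$. This proves \eqref{eq:main}. It follows that $\vec u$ is bounded in $\mathcal H$ and has no strong limit at $t=0$. Since $u=v$ for $|x|>|t|$, the origin is the only singular point. Theorem \ref{thm:main} is proved.

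In the two-sided case, the bubbles tend weakly to zero. So $\vec u$ is weakly continuous at $t=0$ with value $\vec v$, and $u$ is a distributional solution across $t=0$. By \eqref{eq:main}, the energy and momentum on each side are those of $\vec v$ plus those of the traveling waves. With momentum defined as $-\int\partial_tu\nabla u$, the energy-momentum vector of $Q_\ell$ is $E(Q,0)(1,\ell)/\sqrt{1-|\ell|^2}$. This gives the last assertion of Theorem \ref{thm:two}.
\end{proof}

\end{document}
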